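\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathtools}
\usepackage[margin=2.2cm]{geometry}
\usepackage[shortlabels]{enumitem}
\setlist[enumerate,1]{label=(\alph*),leftmargin=*}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\theoremstyle{definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\A}{\mathbb{A}}\newcommand{\C}{\mathbb{C}}\newcommand{\D}{\mathbb{D}}
\renewcommand{\P}{\mathbb{P}}\newcommand{\Q}{\mathbb{Q}}\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}\newcommand{\cF}{\mathcal{F}}\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}\newcommand{\cO}{\mathcal{O}}\newcommand{\cS}{\mathcal{S}}
\newcommand{\bS}{\mathbf{S}}\newcommand{\bE}{\mathbf{E}}\newcommand{\bU}{\mathbf{U}}
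\newcommand{\reg}{^{\mathrm{reg}}}
\renewcommand{\epsilon}{\varepsilon}\renewcommand{\leq}{\leqslant}\renewcommand{\geq}{\geqslant}
\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\Sym}{Sym}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Cl}{Cl}\DeclareMathOperator{\Frac}{Frac}\DeclareMathOperator{\wt}{wt}

\begin{document}
\title[Very free curves on smooth loci of del Pezzo surfaces]{Very free curves on smooth loci of del Pezzo surfaces in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a klt del Pezzo surface over an algebraically closed field of characteristic $p>0$. We show that the smooth locus of $X$ contains a very free rational curve if and only if it carries no nonzero symmetric differential. There is no restriction on $p$ or on the Picard rank. Over $\C$ such curves always exist, by a theorem of Keel--McKernan \cite{KM99}. As a consequence, in every characteristic, smooth surfaces of negative logarithmic Kodaira dimension are $\A^1$-uniruled.
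\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A normal projective surface $X$ is \emph{del Pezzo} if $-K_X$ is ample. A morphism $f\colon \P^1\to U$ to a smooth variety is a \emph{very free rational curve} if $f^*T_U$ is ample. Such a curve exists exactly when $U$ is separably rationally connected. We work over an algebraically closed field $k$ of characteristic $p>0$.

Over $\C$, Miyanishi and Tsunoda conjectured that the smooth locus of a klt del Pezzo surface of Picard rank one is covered by complete rational curves. This was the case left open by their structure theory of open surfaces \cite{MT84}. Keel and McKernan proved that, in any rank, the smooth locus is rationally connected \cite[Corollary 1.6]{KM99}, and C.~Xu showed that a very free curve passes through each of its points \cite{Xu12}. Recently Chen and Tseng established logarithmic bend-and-break over $\C$ \cite{CT26a}, which led to the analogous theorem for complex klt Fano varieties of any dimension \cite{Xu26,CT26b}.

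These proofs pass from a covering family to a free curve by generic smoothness, and in positive characteristic their conclusion is false. Koll\'ar observed that for $p=2$ the del Pezzo surface with seven nodes has no free curve in its smooth locus, see \cite{Xu12}. For any $p$, if the rays of a toric del Pezzo surface generate a sublattice of index divisible by $p$, then its smooth locus has a nonzero regular form $d\chi/\chi$, and so has no very free curve. Our goal is to show that symmetric differentials are the only obstruction.

\begin{theorem}[Very free curves in the smooth locus]\label{thm:main}
Let $X$ be a klt del Pezzo surface over $k$ and let $U=X\reg$. The following conditions are equivalent.
\begin{enumerate}
\item\label{item:vf} The surface $U$ contains a very free rational curve.
\item\label{item:sym} We have $H^0(U,\Sym^m\Omega_U)=0$ for every $m>0$.
\item\label{item:pos} For some ample divisor $H$ on $X$, every invertible subsheaf $\cM\subseteq\Omega_U$ satisfies $\cM\cdot H<0$.
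\end{enumerate}
\end{theorem}

The theorem includes $p=2,3,5$, where klt singularities need not be quotient singularities and may have wild local fundamental groups. The proof uses no classification of del Pezzo surfaces in characteristic $p$, such as the one given for rank one and $p>3$ in \cite{Lac24}.

A surface is \emph{$\A^1$-uniruled} if it is dominated, possibly inseparably, by $\A^1\times C$ for some curve $C$. Theorem \ref{thm:main} yields the following extension of the main implication of \cite[Theorem 1.1]{KM99}.

\begin{corollary}[Surfaces of negative logarithmic Kodaira dimension]\label{cor:uniruled}
Every smooth quasi-projective surface over $k$ of logarithmic Kodaira dimension $-\infty$ is $\A^1$-uniruled.
\end{corollary}

This was proved by Russell for surfaces connected at infinity \cite{Rus81}, and by Palka--Pe{\l}ka for surfaces having a minimal model with nonzero boundary \cite[Corollary 1.4]{PP24}. We use the latter result. The jet construction of \cite{CT26a} is written over $\C$; it may well adapt to give another proof of Corollary \ref{cor:uniruled}, but it does not address separability, which is the content of Theorem \ref{thm:main}. We do not decide whether $U$ is always inseparably rationally connected when \ref{thm:main}\ref{item:sym} fails.

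Our proof starts with a very free curve on the resolution of $X$ and keeps it very free at each step. Call its points over the singular locus \emph{punctures}. First we make the number of punctures arbitrarily small compared with the positivity of the curve, using a Grauert--M\"ulich argument for Frobenius twists. Then we cancel the local monodromy at each puncture by attaching a tree of orbifold curves, obtained by specialization from characteristic zero. Finally we move the curve off the singular points. The last step is possible because wild singularities force a global $1$-form or an \'etale cover of $U$.

\section{Preliminaries}

\subsection{Del Pezzo surfaces}
For a klt del Pezzo surface $X$ we put $U=X\reg$, denote by $\pi\colon S\to X$ the minimal resolution, and by $E$ its reduced exceptional divisor. We say that $U$ is \emph{positive} if it satisfies \ref{thm:main}\ref{item:pos}, and \emph{simply connected} if its \'etale fundamental group is trivial. Recall that klt surface singularities are rational and $\Q$-factorial.

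We fix an effective divisor $Z$ with support $E$ such that $S$ is the blowup of an ideal $\mathfrak b\subseteq\cO_X$ with $\mathfrak b\cO_S=\cO_S(-Z)$, and $T_S(-Z)$ is generated by sections locally over $X$. Write $\pi^*K_X=K_S+\Delta$, so $\Delta\geq 0$. For small rational $\delta>0$ the divisor
\begin{equation}\label{eq:ample}
A=-(K_S+\Delta+\delta Z)
\end{equation}
is ample.

\begin{lemma}[Standard properties]\label{lem:basic}\
\begin{enumerate}
\item\label{item:cone} The closed cone of curves of $S$ is spanned by finitely many smooth rational curves. If $\rho(S)\geq 3$, they have negative self-intersection.
\item\label{item:rational} The surface $S$ is rational, and $H^1(X,\cO_X)=H^2(X,\cO_X)=0$.
\item\label{item:cover} The normalization of $X$ in a connected finite \'etale cover of $U$ is a klt del Pezzo surface.
\end{enumerate}
\end{lemma}
\begin{proof}
The divisor $K_S+A$ is nonpositive on each curve not contained in $E$. So an extremal ray is spanned by a component of $E$ or is $(K_S+\frac12A)$-negative, and \ref{item:cone} follows from Mori's cone theorem. In particular $S$ does not map onto an irrational curve. Since $\kappa(S)=-\infty$, we get \ref{item:rational}. Part \ref{item:cover} follows from \cite[2.42--2.43]{Kol13}.
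\end{proof}

\subsection{Smoothing}
The letter $q$ always denotes a power of $p$. For $f\colon\P^1\to S$ we put $f^{[q]}(t)=f(t^q)$, and we let $\mu(f)$ be the least degree of a line summand of $f^*T_S$. Thus $\mu(f^{[q]})=q\mu(f)$, and $f$ is very free if and only if $\mu(f)>0$. A general deformation of a very free curve avoids a given finite set and meets a given reduced curve transversally, because the evaluation of $1$-jets is smooth.

Our smoothings produce curves over extensions of $k$. Outside Section \ref{sec:few} we only use properties of these curves which are of finite type over $k$, and we specialize back to $k$ without comment.

\begin{lemma}[Extending a map from a thickening]\label{lem:extend}
Let $\cC$ be a regular scheme or tame Deligne--Mumford stack, proper and flat of relative dimension one over $k[[\epsilon]]$, with special fiber $\cC_0$. Let $W$ be an effective divisor on $\cC$, and let $h$ be a morphism from the divisor $\cC_0+W$ to a smooth proper variety or tame Deligne--Mumford stack, with tangent bundle $T$. If $H^1(\cC_0,h^*T(-W)|_{\cC_0})=0$, then $h$ extends to $\cC$.
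\end{lemma}
\begin{proof}
For $j\geq1$ the ideal of $j\cC_0+W$ in $(j+1)\cC_0+W$ has square zero and is isomorphic to $\cO(-W)|_{\cC_0}$. So all obstructions lie in the given group. The resulting formal morphism is algebraic by Grothendieck's existence theorem.
\end{proof}

\begin{lemma}[Attaching arbitrary teeth]\label{lem:teeth}
Let $f,b_1,\dots,b_r\colon\P^1\to S$ satisfy $b_j(0)=f(c_j)$ for distinct points $c_j$. Put $m_j=\max\{1,-\mu(b_j)\}$. Assume that $q\geq m_j$ for all $j$ and that $a=q\mu(f)-\sum m_j$ is positive. Then there is a rational curve $f'$ over $k((\epsilon))$ of class $q[f]+\sum[b_j]$ with $\mu(f')\geq a$. At the generic point of the special fiber of $\P^1_{k[[\epsilon]]}$ it reduces to $f^{[q]}$.
\end{lemma}
\begin{proof}
Let $\cC$ be the blowup of $\P^1_{k[[\epsilon]]}$ at the points $c_j^{1/q}$ of the special fiber, so $\cC_0=C+\sum B_j$. If $t$ is a coordinate at $c_j^{1/q}$, then $\epsilon/t$ retracts a neighborhood of $B_j$ onto $B_j$ and contracts $C$. Define $h$ as $b_j(\epsilon/t)$ on $m_jB_j$ and as $f^{[q]}$ on $C$. Both maps are constant on $C\cap m_jB_j$, so they glue. Put $W=\sum(m_j-1)B_j$ and $\cF=h^*T_S(-W)|_{\cC_0}$.

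We have $H^1(\cF|_{B_j})=0$, and the summands of $\cF|_C(-\sum B_j)$ have degree at least $a$. Hence $H^1(\cF)=H^1(\cF(-(a+1)P))=0$, where $P$ is a section through a general point of $C$. Lemma \ref{lem:extend} gives $f'$, and semicontinuity gives $\mu(f')\geq a$.
\end{proof}

\section{Rational curves on open surfaces}

In this section we deduce Theorem \ref{thm:main} and Corollary \ref{cor:uniruled} from the following special case, proved in Section \ref{sec:proof}, and from the finiteness of $\pi_1(U)$ for positive $U$, see Proposition \ref{prop:lift}\ref{item:finite}.

\begin{proposition}[The simply connected case]\label{prop:main}
Let $X$ be a klt del Pezzo surface. If $U$ is positive and simply connected, then it contains a very free rational curve.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:main}]
\ref{item:vf}$\Rightarrow$\ref{item:sym} A symmetric differential vanishes along each very free curve, and these curves cover a dense subset of $U$.

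\ref{item:sym}$\Rightarrow$\ref{item:pos} We may assume that some saturated invertible subsheaf $\cM_0\subseteq\Omega_U$ has nonnegative degree for some polarization. By \ref{item:sym} no multiple of $\cM_0$ is effective, so by Lemma \ref{lem:basic} it is not pseudoeffective. Hence it has negative degree for another polarization. On the segment between the two we find a rational ample class $H$ with $K_X\cdot H<\cM_0\cdot H<0$. If an invertible subsheaf $\cM\subseteq\Omega_U$ is not contained in $\cM_0$, then $\cM\otimes\cM_0$ injects into $\omega_U$, so $\cM\cdot H\leq(K_X-\cM_0)\cdot H<0$.

\ref{item:pos}$\Rightarrow$\ref{item:vf} The universal cover $U'\to U$ is finite. It is positive for the pullback of $H$. Indeed, since $K_X\cdot H<0$, a saturated invertible subsheaf of $\Omega_{U'}$ of nonnegative degree would be the maximal destabilizing subsheaf, and would descend to $U$. By Lemma \ref{lem:basic}\ref{item:cover} and Proposition \ref{prop:main} there is a very free curve in $U'$. Its image in $U$ is very free.
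\end{proof}

For the corollary we need the following result.

\begin{theorem}[{\cite[Corollary 1.4]{PP24}}]\label{thm:PP}
Let $D$ be a reduced snc divisor on a smooth projective surface $Y$ with $\kappa(K_Y+D)=-\infty$. If $(Y,D)$ has a minimal model with nonzero boundary, in particular if $D$ is not negative definite, then $Y\setminus D$ is $\A^1$-uniruled.
\end{theorem}

The next lemma is a version of the argument with tigers from \cite{KM99}.

\begin{lemma}\label{lem:tiger}
Let $X$ be a $\Q$-factorial del Pezzo surface of Picard rank one and let $\Sigma\subseteq X$ be finite. If $X$ is not klt or $K_X^2>4$, then $X\reg\setminus\Sigma$ is $\A^1$-uniruled.
\end{lemma}
\begin{proof}
There are an effective $\Q$-divisor $G\equiv-\lambda K_X$ with $\lambda<1$ and an exceptional divisor $D_0$ of discrepancy at most $-1$ over $(X,G)$. Indeed, take $G=0$ in the first case, and in the second use Riemann--Roch to find $G$ of multiplicity at least $2$ at a smooth point. Let $\sigma\colon Y\to X$ be a resolution whose reduced exceptional divisor $D$ is snc and contains $D_0$ and $\sigma^{-1}(\Sigma)$.

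Put $L=-\sigma^*K_X$. Let $\hat D_0$ be the exceptional $\Q$-divisor with coefficient one at $D_0$ which is orthogonal to the other components of $D$. Let $s\geq0$ be the largest number for which $N=L-s\hat D_0$ is nef. Since $N$ is orthogonal to the components of $D-D_0$, we have
\[
(K_Y+D)\cdot N\leq\sigma^*(K_X+G)\cdot N=-(1-\lambda)L^2<0.
\]

Assume $N^2>0$, and write $N$ as a sum of an ample and an effective divisor. By the maximality of $s$, some component $B$ of the latter has $N\cdot B=0<\hat D_0\cdot B$. This curve is not exceptional, so $D+B$ is not negative definite, as $\rho(X)=1$. On a log resolution of $(Y,D+B)$ the log canonical divisor is negative on the pullback of $N$. Thus Theorem \ref{thm:PP} applies.

Assume $N^2=0$. Since $K_Y\cdot N<0$, the cone theorem gives a $K_Y$-negative extremal ray orthogonal to $N$. If it is spanned by a $(-1)$-curve, contract it and repeat. By the Hodge index theorem we find that $N$ is proportional to a fiber $F$ of a $\P^1$-fibration. Then $D\cdot F\leq1$, so $Y\setminus D$ is $\A^1$-uniruled.
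\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:uniruled}]
Let $V$ be the given surface. A minimal model of its snc completion is a log Mori fiber space \cite{Tan14}. By Theorem \ref{thm:PP} we may assume that it is a klt surface $X$ with zero boundary, so $V$ contains the complement of a finite set in $X\reg$. If $X$ is fibered over a curve, we use the fibers. It remains to show that $X\reg\setminus\Sigma$ is $\A^1$-uniruled whenever $X$ is a $\Q$-factorial del Pezzo surface of rank one and $\Sigma$ is finite.

By Lemma \ref{lem:tiger} and Theorem \ref{thm:main} we may assume that $X$ is klt, $K_X^2\leq4$, and some saturated invertible subsheaf $\cM\subseteq\Omega_U$ has nonnegative degree. Its annihilator $\cG\subseteq T_U$ has class $\cM-K_X$, of positive degree, while $T_U/\cG$ has nonpositive degree. Hence the $p$-th power map $\cG^{\otimes p}\to T_U/\cG$ vanishes. Let $\phi\colon X\to X'$ be the quotient by $\cG$. It is purely inseparable of degree $p$, so $X'$ is $\Q$-factorial of rank one. By \cite{RS76},
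\[
-\phi^*K_{X'}=-K_X+(p-1)c_1(\cG)=-pK_X+(p-1)\cM.
\]
Thus $X'$ is del Pezzo and $K_{X'}^2\geq pK_X^2$. Since $X'$ maps finitely onto the Frobenius twist of $X$, the assertion for $X'$ implies the one for $X$. The volume exceeds $4$ after finitely many such steps, so the process ends.
\end{proof}

\section{Proof of Proposition \ref{prop:main}: removing the punctures}\label{sec:proof}

Let $X$ be a klt del Pezzo surface. We use three results, proved in Sections \ref{sec:few}, \ref{sec:tame} and \ref{sec:lift}.

\begin{proposition}[Curves with few punctures]\label{prop:few}
Assume that $U$ is positive and $\rho(S)\geq3$. For every $J>0$ there is a curve $f\colon\P^1\to S$ which meets $E$ transversally, in smooth points of $E$, and satisfies $\mu(f)>J\,(f\cdot E)$.
\end{proposition}

\begin{definition}[Tame singularities]
A finite extension $R\subseteq R'$ of two-dimensional complete local domains is \emph{tame} if the separable closure of $\Frac R$ in $\Frac R'$ is unramified at all height one primes of the normalization of $R$, and its Galois closure has degree prime to $p$. Purely inseparable extensions are tame, and so are towers of tame extensions. A singularity is \emph{tame} if its complete local ring has a tame extension isomorphic to $k[[u,v]]$.
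\end{definition}

\begin{proposition}[Absence of wild singularities]\label{prop:tame}
If $U$ is positive and simply connected, then all singularities of $X$ are tame.
\end{proposition}

\begin{proposition}[Curves on a lifting]\label{prop:lift}
Assume that $U$ is positive, and let $K=\Frac W(k)$.
\begin{enumerate}
\item\label{item:finite} The \'etale fundamental group of $U$ is finite.
\item\label{item:lifts} The pair $(S,E)$ lifts to a projective, relatively snc pair $(\bS,\bE)$ over $W(k)$.
\item\label{item:one} Assume that $U$ is simply connected. Let $y$ be a section of $\bE$ through a smooth point of $E$, and let $a\geq1$. Then there is a morphism $g\colon\P^1_{\bar K}\to\bS$ with $g(0)=y$ and $g^*\bE=a\cdot[0]$.
\end{enumerate}
\end{proposition}

For the rest of this section $U$ is positive and simply connected. If $\rho(S)\leq2$ then $S$ is $\P^2$ or a Hirzebruch surface and Proposition \ref{prop:main} is clear, so we assume $\rho(S)\geq3$. Choose a tame extension $k[[u,v]]$ at each singular point. Fix $n\geq2$, prime to $p$ and divisible by the degrees of the corresponding Galois closures.

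\subsection{Cancelling the local monodromy}
Let $\cS\to S$ be the stack obtained by taking the $n$-th root of each component of $E$. It is a smooth proper tame Deligne--Mumford stack. For a finite set $\Sigma\subseteq\P^1$ let $\P^1[\Sigma]$ be the $n$-th root stack at the points of $\Sigma$. The \emph{type} of a morphism $f\colon\P^1[\Sigma]\to\cS$ at $c\in\Sigma$ is the isomorphism class of its restriction $B\mu_n\to\cS$ to the gerbe over $c$. Two types are \emph{opposite} if they differ by the inversion of $\mu_n$.

Let $\bar f\colon\P^1\to S$ be the induced map, and let $\mu(f)$ be the least degree of a summand of the pushforward of $f^*T_\cS$ to $\P^1$. The sheaf $T_\cS$ lies between the pullbacks of $T_S(-E)$ and $T_S$. So if $\bar f(\P^1)\not\subseteq E$, then
\begin{equation}\label{eq:compare}
\mu(\bar f)-\bar f\cdot E\leq\mu(f)\leq\mu(\bar f).
\end{equation}
We say that $f$ is \emph{$J$-free} if $\bar f(\P^1)\not\subseteq E$ and $\mu(f)>J\,(\bar f\cdot E)$.

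\begin{lemma}[Attaching an orbifold curve]\label{lem:move}
Let $f\colon\P^1[\Sigma]\to\cS$ be $J$-free and let $b\colon\P^1[\Sigma']\to\cS$ be arbitrary. Assume that their types at $c\in\Sigma$ and $c'\in\Sigma'$ are opposite. Then there is a $J$-free morphism whose marked points correspond to $(\Sigma\setminus c)\sqcup(\Sigma'\setminus c')$ and have the same types.
\end{lemma}
\begin{proof}
Take $q\equiv1\pmod n$. The twist $f^{[q]}$ is defined on $C=\P^1[\Sigma^{1/q}]$ and has the same types as $f$. Put $B=\P^1[\Sigma']$, and let $t,t'$ be coordinates on the coarse spaces of $C,B$ vanishing at $c^{1/q},c'$. Consider the family $\{tt'=\epsilon^n\}\subseteq\P^1\times\P^1$ over $k[[\epsilon]]$. Replace its node by the stack $[\{\tau\tau'=\epsilon\}/\mu_n]$, where $\tau^n=t$, $\tau'^n=t'$ and $\mu_n$ acts with weights $(1,-1)$. Then take $n$-th roots along the sections $t=\mathrm{const}$ and $t'=\mathrm{const}$ through the remaining marked points of $C$ and $B$, respectively. We get a regular stack $\cC$ with $\cC_0=C+B$ and marked gerbes $\Theta=\Theta_C+\Theta_B$.

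The two projections retract neighborhoods of $C+\Theta_C$ and $B+\Theta_B$ onto $C$ and $B$. Composing them with $f^{[q]}$ and $b$ gives morphisms on $C+\Theta_C$ and on $mB+\Theta_B$. If $q\geq m$, then on the intersection both factor through the residual gerbe of the node, where they agree by assumption. So they glue to a morphism $h$ on $\cC_0+W$, where $W=(m-1)B+\Theta$.

Put $\cF=h^*T_\cS(-W)|_{\cC_0}$. As $\cO(-B)|_B$ has positive degree, we can fix $m$, independent of $q$, such that $H^1(\cF|_B)=0$. The summands of the pushforward of $\cF|_C(-B)$ have degree at least $q\mu(f)-m-\#\Sigma$. As in Lemma \ref{lem:teeth}, for large $q$ the map $h$ extends to $\cC$, and its generic fiber $f'$ satisfies
\[
\mu(f')\geq q\mu(f)-m-\#\Sigma,\qquad \bar f'\cdot E=q\,(\bar f\cdot E)+\bar b\cdot E.
\]
Hence $f'$ is $J$-free for large $q$. Its types are prescribed by $h|_\Theta$.
\end{proof}

\begin{lemma}\label{lem:untwisted}
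For every $J>0$ there is a $J$-free morphism $\P^1\to\cS$ without marked points.
\end{lemma}
\begin{proof}
By Proposition \ref{prop:few} and \eqref{eq:compare} there is a $J$-free morphism $f\colon\P^1[\Sigma]\to\cS$ whose type at each $c\in\Sigma$ consists of a smooth point $y_c$ of $E$ and the identity of $\mu_n$. Fix $c$, lift $y_c$ to a section of $\bE$, and apply Proposition \ref{prop:lift}\ref{item:one} with $a=n-1$. The resulting curve is a one-pointed twisted stable map of genus zero to the $n$-th root stack of $(\bS,\bE)$. By the properness theorem \cite[Theorem 1.4.1]{AV02} it specializes to a twisted stable map to $\cS$.

Its source is a tree with balanced nodes, and the type of its marked point is opposite to the type of $f$ at $c$. All stabilizers have order dividing $n$. So each component defines a morphism $\P^1[\Sigma']\to\cS$, where $\Sigma'$ is its set of special points, and the two types at each node are opposite. Attach these components one by one using Lemma \ref{lem:move}, starting from the one with the marked point and moving outwards. At the end, $c$ and all new marked points have been removed. Repeat this for every $c\in\Sigma$.
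\end{proof}

\subsection{Moving off the singular points}

\begin{proof}[Proof of Proposition \ref{prop:main}]
By Lemma \ref{lem:untwisted} and \eqref{eq:compare} there is a curve $f\colon\P^1\to S$, not contained in $E$, which lifts to $\cS$ and satisfies $\mu(f)>2\,(f\cdot Z)$.

Let $c$ be a puncture over $x\in X$, with local coordinate $t$. By purity and Abhyankar's lemma, the separable part of the chosen extension of $\hat\cO_{X,x}$ defines a finite \'etale cover of $\cS\times_X\Spec\hat\cO_{X,x}$. The formal germ of $f$ at $c$ lifts to this cover. After replacing $f$ by some $f^{[q]}$, the germ of $\pi\circ f$ at every puncture therefore lifts to an arc $(u(t),v(t))$ in $\Spec k[[u,v]]$, say with $v\neq0$. Then $(u(t)+\epsilon,v(t))$ defines a morphism $\Spec k[[t,\epsilon]]\to X$ along which $\mathfrak b$ pulls back to a $(t,\epsilon)$-primary ideal.

Let $\cC\to\P^1_{k[[\epsilon]]}$ be obtained by blowing up base points of these ideals until they become invertible, and let $W$ be the divisor which they define. Write $\cC_0=C+B$, where $C$ is the proper transform of the special fiber. The formal neighborhood of $B$ maps to $S$, and $Z$ pulls back to $W$. Together with $f$ on $C$, this defines $h\colon\cC_0+W\to S$. We have $W\cdot C=f\cdot Z$. Each blowup centered on a proper transform of the special fiber contributes $1$ to $B\cdot C$ and at least $1$ to $W\cdot C$, so $B\cdot C\leq f\cdot Z$.

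Put $\cF=h^*T_S(-W)|_{\cC_0}$. By the choice of $Z$ the sheaf $\cF|_B$ is globally generated. Since $H^1(\cO_B)=0$, we get $H^1(\cF|_B)=0$. The summands of $\cF|_C(-B)$ have degree at least $\mu(f)-2\,(f\cdot Z)>0$. As in Lemma \ref{lem:teeth}, $h$ extends to $\cC$, with very free generic fiber $f'$. The line bundles $h^*\cO(Z)$ and $\cO(W)$ have equal degrees on each component of $\cC_0$, so $f'\cdot Z=W\cdot\cC_0=0$. Since $f'$ is not contained in $E$, it is disjoint from $E$.
\end{proof}

\section{Proof of Proposition \ref{prop:few}: curves with few punctures}\label{sec:few}

We change the class of a very free curve by attaching negative curves; compare the cancellation of exceptional contacts in \cite{Xu26}. Each such step uses up some positivity. We recover it by twisting and deforming.

Let $k'\supseteq k$ be algebraically closed. Call $f\colon\P^1_{k'}\to S$ \emph{primitive} if it is dominant as a morphism of $k$-schemes and $k(S)$ is separably closed in $k'(t)$. By Bertini's irreducibility theorem, the image of the geometric generic line under a birational map $\P^2\dashrightarrow S$ is primitive. If $f$ is primitive, so is $f^{[q]}$.

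If $f$ reduces to a primitive map along a valuation of $k'/k$, then $f$ is primitive. Indeed, the Gauss extension of the valuation to $k'(t)$ is trivial on $k(S)$, hence on each algebraic extension of $k(S)$ in $k'(t)$, and such an extension embeds into the residue field.

Call a component $M$ of $\Hom(\P^1,S)$ \emph{good} if its geometric generic member $f$ is very free and primitive, and put $\mu(M)=\mu(f)$. By the above, every very free primitive map lies on a good component. In particular, the component $M_q$ containing $f^{[q]}$ is good.

\begin{lemma}[A Grauert--M\"ulich estimate for Frobenius twists]\label{lem:GM}
Let $M$ be a good component of class $\beta$. Let $d>0$ be such that $-K_S\cdot\beta\geq2d$ and $\cM\cdot\beta\leq-d$ for every invertible subsheaf $\cM\subseteq\Omega_S$. Then there is $r$ such that $\mu(M_q)\geq qd-r$ for all $q$.
\end{lemma}
\begin{proof}
Let $e\colon V\to Y$ be a smooth morphism of varieties and let $\theta$ be a rational lift of $e$ to a $\P^1$-bundle over $Y$. Define the \emph{order} of $\theta$ as the vanishing order along the diagonal of $V\times_YV$ of the difference of its two pullbacks. The order is unchanged by a flat base change of $Y$. It does not decrease under pullback to another variety smooth over $Y$, when this pullback is defined, and it is unchanged under a smooth pullback.

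Let $M^\circ\subseteq M$ be a dense open set on which $f^*T_S\cong\cO(a)\oplus\cO(b)$ with $a\geq b\geq1$. We may assume $b<d$, so $a>b$. The evaluation $e\colon M^\circ\times\P^1\to S\times\P^1$ is smooth, and the subbundles $\cO(a)$ define a lift $\theta$ to $\P(T_S)\times\P^1$. Let $r(M)$ be its order. On $\{f\}\times\P^1$ the relative tangent bundle $T_e$ is the kernel of $H^0(f^*T_S)\otimes\cO\to f^*T_S$, which is a sum of copies of $\cO(-1)$. If $r(M)$ is finite, the leading term of the difference gives, for general $f$, a nonzero section of $\Sym^{r(M)}T_e^\vee\otimes\cO(b-a)$. Hence
\begin{equation}\label{eq:gap}
a-b\leq r(M).
\end{equation}

Suppose $r(M)=\infty$. Then $\theta$ is constant on connected components of general fibers of $e$. It is also invariant under translations of the source, so it is algebraic over $k(S)$, and separable because $e$ is smooth. By primitivity it is defined over $k(S)$. Let $\cM\subseteq\Omega_S$ be the saturated annihilator of this direction. A general $f$ avoids the finitely many points where $\cM$ is not a subbundle, so $b=-\cM\cdot\beta\geq d$, a contradiction.

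Let $a_q\geq b_q$ be the generic splitting degrees on $M_q$. Since $a_q+b_q\geq2qd$, it suffices by \eqref{eq:gap} to prove that $r(M_q)\leq r(M)$ whenever $q>1$ and $a_q>b_q$. After shrinking, twisting embeds $M^\circ$ as a smooth closed subvariety of an open subset of the very free locus of $M_q$. Blow it up, and let $G$ be the exceptional divisor. The lift $\theta_q$ is defined at the generic point of $G\times\P^1$. There the subbundles $\cO(a_q)$ specialize to a rank one subsheaf of $\cO(qa)\oplus\cO(qb)$ of degree $a_q>qb$, which must lie in $\cO(qa)$. So the restriction of $\theta_q$ to $G\times\P^1$ is obtained from $\theta$ by the flat base change $t\mapsto t^q$ and the smooth pullback along $G\to M^\circ$. Its order is $r(M)$, hence $r(M_q)\leq r(M)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:few}]
Let $C_i$ be the curves from Lemma \ref{lem:basic}\ref{item:cone} and put $n_i=-C_i^2$, so $T_S|_{C_i}\cong\cO(2)\oplus\cO(-n_i)$. By interpolation in birational coordinates, there is a rational curve which meets the generic line and every $C_i$, and is contained in no $C_i$. Attaching it to a high twist of the generic line by Lemma \ref{lem:teeth}, we get a good component whose class $\beta_0$ satisfies $\beta_0\cdot C_i\geq1$ for all $i$.

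Let $H$ be as in \ref{thm:main}\ref{item:pos}. Let $L$ be a Cartier multiple of $\pi^*H$ so large that $-K_S\cdot L\geq2$ and $L-\beta_0\equiv\sum a_iC_i$ with rational $a_i\geq0$. For $s\in[0,1)$ put $\beta_s=(1-s)\beta_0+sL$. For every invertible subsheaf $\cM\subseteq\Omega_S$ we have
\[
-K_S\cdot\beta_s\geq2,\qquad\cM\cdot\beta_s\leq-1,\qquad\beta_s\cdot C_i\geq1-s,\qquad\beta_s\cdot E=(1-s)\,\beta_0\cdot E.
\]
Indeed, the first two inequalities hold for $\beta_0$ since it is very free, and for $L$ by its choice and by positivity.

Say that $s$ is \emph{reached} if some good component has class $d\beta_s$ with $d>0$. By Lemma \ref{lem:GM} we can then take $d$ arbitrarily large and assume that the generic member $f$ has $\mu(f)\geq d/2$. As $f\cdot E=d(1-s)\,\beta_0\cdot E$, it suffices to reach values arbitrarily close to $1$.

Fix $q\geq\max n_i$ and $c\in(0,1)$ such that $ca_i\leq1$ for all $i$ and $c\sum a_in_i<q/2$. Let $s$ be reached, with $d$ and $f$ as above. For large $d$ there is an integer $\kappa$ such that all $\kappa a_i$ are integers and
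\[
\tfrac12cd(1-s)\leq\kappa\leq cd(1-s).
\]
The curve $f$ meets $C_i$ transversally, away from the other $C_j$, in at least $d(1-s)\geq\kappa a_i$ points. Attach a copy of $C_i$ at $\kappa a_i$ of them. Since $\kappa\sum a_in_i<qd/2$, Lemma \ref{lem:teeth} gives a very free primitive curve of class $qd\beta_s+\kappa(L-\beta_0)=qd\beta_{s'}$, where $s'=s+\kappa/(qd)$. So $s'$ is reached, and $0<1-s'\leq(1-\frac{c}{2q})(1-s)$. Starting from $s=0$ and iterating, we approach $1$.
\end{proof}

\section{Proof of Proposition \ref{prop:tame}: klt singularities in small characteristic}\label{sec:tame}

\begin{lemma}[A local dichotomy]\label{lem:local}
Let $(R,\mathfrak m)$ be the complete local ring of a klt surface singularity. Then $R$ is tame, or Frobenius maps some line in $H^1(\Spec R\setminus\{\mathfrak m\},\cO)$ into itself.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:tame}]
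By Lemma \ref{lem:basic}\ref{item:rational} the group $H^1(U,\cO_U)$ is the direct sum of the local groups in Lemma \ref{lem:local}, compatibly with Frobenius $F$. So a singularity which is not tame gives a nonzero $\eta\in H^1(U,\cO_U)$ with $F\eta=\eta$ or $F\eta=0$. In the first case $U$ has a nontrivial Artin--Schreier cover. In the second, the sequence $0\to\cO_U\to F_*\cO_U\to d\cO_U\to0$ gives a nonzero regular $1$-form on $U$. Both are excluded by assumption.
\end{proof}

In the rest of this section we prove Lemma \ref{lem:local}. For rational double points, compare Artin's computations \cite{Art77}. Equation \eqref{eq:splice} below is an analogue of the equations of universal abelian covers in \cite{Oku06}.

\subsection{An equation for a fork}
The resolution graph of $R$ is a chain or a fork \cite[3.40]{Kol13}. A chain gives a toric singularity \cite[\S2]{LN13}, which is tame. So assume that it is a fork with branching curve $E_0$, where $E_0^2=-b\leq-2$. Let $d_i/e_i$ be the continued fractions of the three twigs, read from $E_0$. We have $d_1=2$, and $\{d_2,d_3\}$ is $\{2,d\}$, $\{3,3\}$, $\{3,4\}$ or $\{3,5\}$.

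Let $Y\to\Spec R$ be obtained by contracting the twigs to points $P_i\in E_0$. Since $R$ is a rational singularity, line bundles on its resolution are classified by their degrees on exceptional curves \cite{Lip69}. It follows that
\[
\Cl(Y)=\langle\xi_1,\xi_2,\xi_3\mid d_1\xi_1=d_2\xi_2=d_3\xi_3\eqqcolon h\rangle,\qquad\Cl(R)=\Cl(Y)/\langle Q\rangle,\qquad Q=-[E_0]=bh-\textstyle\sum e_i\xi_i.
\]
The class of a divisor on $Y$ is read off from its restriction to $E_0$, with $\xi_i$ corresponding to $P_i/d_i$. Thus $\deg\xi_i=1/d_i$ and $\deg Q>0$.

Choose curves $\Gamma_i\subseteq\Spec R$ whose proper transforms have classes $\xi_i$. Let $\Lambda$ be the kernel of the map $\Z^3\to\Cl(R)$ which they define. Choose $x_1,x_2,x_3$ in an algebraic closure of $\Frac R$ such that for $\lambda\in\Lambda$ the monomial $x^\lambda$ lies in $\Frac R$ and has divisor $\sum\lambda_i\Gamma_i$. We are free to multiply the values $x^\lambda$ on a basis of $\Lambda$ by arbitrary units of $R$. The extension $R\subseteq R'=R[x_1,x_2,x_3]$ is tame, because at each height one prime its fraction field is generated by roots of units.

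Call $g=\varphi x^\lambda$, with $\varphi\in\Frac R$, \emph{homogeneous} if the divisor $\operatorname{div}\varphi+\sum\lambda_i\Gamma_i$ is effective. Let $\wt g\in\Cl(Y)$ be the class of its proper transform. If $g/g'\in\Frac R$ has order $j$ along $E_0$, then $\wt g=\wt g'+jQ$.

We claim that every homogeneous $g$ is a series in monomials of weights $\wt g+jQ$ with $j\geq0$. Write $\wt g=ah+\sum\lambda_i\xi_i$ with $0\leq\lambda_i<d_i$. The proper transform restricts on $E_0$ to the sum of $\sum\lambda_iP_i/d_i$ and an effective integral divisor of degree $a$. Hence $g/(x^\lambda x_1^{ad_1})$ restricts to a polynomial of degree at most $a$ in the coordinate $x_2^{d_2}/x_1^{d_1}$ of $E_0$. Subtracting the corresponding monomials from $g$ raises its weight by a positive multiple of $Q$. The claim follows by iteration and completeness.

Thus $R'$ is a quotient of $k[[x_1,x_2,x_3]]$. Applying the above procedure to $x_3^{d_3}$ and collecting the multiples of each $x_i^{d_i}$, we get a relation
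\begin{equation}\label{eq:splice}
A_1x_1^{d_1}+A_2x_2^{d_2}+A_3x_3^{d_3}+\sum_{j\geq1}c_jm_j=0,\qquad A_i\in R^*,\ c_j\in k.
\end{equation}
Here $m_j$ is the monomial of weight $h+jQ$ whose $i$-th exponent is less than $d_i$ for all $i$. There are finitely many such monomials, and $m_j$ exists if and only if
\begin{equation}\label{eq:exists}
\textstyle\sum_i\lceil je_i/d_i\rceil=jb+1.
\end{equation}
The exponents of $x_1^{d_1}/x_3^{d_3}$, of $x_2^{d_2}/x_3^{d_3}$ and of any Laurent monomial of weight $Q$ form a basis of $\Lambda$. So if $c_j=0$ for $j\geq2$, we can arrange that $A_1=A_2=A_3=1$ and $c_1\in\{0,1\}$.

\begin{lemma}\label{lem:two}\
\begin{enumerate}
\item\label{item:trinomial} If all $c_j$ vanish, then $R$ is tame.
\item\label{item:line} Put $\delta_j=-jb+\sum_i\lfloor je_i/d_i\rfloor$. If $b=2$ and $\delta_j=-1$ for $2\leq j\leq p$, then the second alternative of Lemma \ref{lem:local} holds.
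\end{enumerate}
\end{lemma}
\begin{proof}
\ref{item:trinomial} Let $d_i'$ be the prime-to-$p$ part of $d_i$. The ring $R'$ is purely inseparable over $R''=k[[X_1,X_2,X_3]]/(\sum X_i^{d_i'})$, so it is contained in some $(R'')^{1/q}$. If some $d_i'$ equals $1$, then $R''$ is regular. Otherwise $R''$ is a classical Kleinian singularity, the quotient of a smooth germ by a group of order prime to $p$ acting freely off the origin.

\ref{item:line} The quotient $\cO_Y(jE_0)/\cO_Y((j-1)E_0)$ is a line bundle on $E_0$ of degree $\delta_j$, which is negative for $j\geq1$. So the groups $H_j=H^1(Y,\cO_Y(jE_0))$, $j\geq0$, form an increasing filtration of $H^1(Y\setminus E_0,\cO)$, with $H_0=0$. By assumption $H_1=H_p$ is one-dimensional, and Frobenius maps $H_1$ to $H_p$.
\end{proof}

\subsection{Case $p\neq2$}
Let $j$ be the least index with $c_j\neq0$. Suppose that $x_i^{d_i-1}$ divides $m_j$ for some $i$ with $p\nmid d_i$. Then we replace $x_i$ by the homogeneous element $x_i+c_jm_j/(d_iA_ix_i^{d_i-1})$, which still has weight $\xi_i$. This increases $j$. By Lemma \ref{lem:two}\ref{item:trinomial} we may therefore assume that $j$ exists and that no such $i$ does. In particular $m_j=x_2^\alpha x_3^\beta$, where
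\[
\alpha/d_2+\beta/d_3=1+j\deg Q>1.
\]
Ordering the twigs so that $d_2\leq d_3$, we get $d_2=3$ and one of the following cases.
\[
\begin{array}{c|ccccc}
p&3&3&3&3&5\\\hline
d_3&3&4&5&5&5\\
(\alpha,\beta)&(2,2)&(2,2)&(2,2)&(2,3)&(1,4)\\
j\deg Q&2/6&2/12&2/30&8/30&4/30
\end{array}
\]
For $d_3=3,4,5$ the number $\deg Q=b-\sum e_i/d_i$ is an odd multiple of $1/6$, $1/12$, $1/30$, respectively. By the last row it equals this fraction. Hence $b=2$ and $e_i=d_i-1$ for all $i$. Now $\delta_2=\delta_3=-1$, and if $d_3=5$ then also $\delta_4=\delta_5=-1$. So Lemma \ref{lem:two}\ref{item:line} applies.

\subsection{Case $p=2$}
If $b\geq3$ then \eqref{eq:exists} has no solution, so assume $b=2$. If $e_i/d_i\geq\frac12$ for all $i$, then $\delta_2=-1$ and Lemma \ref{lem:two}\ref{item:line} applies. So we may order the twigs in such a way that $e_3/d_3<\frac12$.

Then \eqref{eq:exists} holds only for $j=1$. Indeed, for even $j$ its left-hand side is at most $\frac j2+j+\frac j2$. For odd $j\geq3$ it is at most $\frac{j+1}2+(j-1)+\frac{j+1}2$ if $e_2/d_2\leq\frac23$. Otherwise $e_3/d_3=\frac13$, and it is at most $\frac{j+1}2+j+\frac{j-1}2$. Each bound equals $2j$. Renaming the variables, we are left with the relation
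\[
x^2+xM+y^{d_2}+z^{d_3}=0,\qquad M=y^{d_2-e_2}z^{d_3-e_3}.
\]
Put $m=y^{d_2}/M^2$ and $N=M^2/z^{d_3}$. These Laurent monomials in $y,z$ are multiplicatively independent, and both exponents of $N$ are positive. Choose $q\geq2$ such that both exponents of $Nm^{1/q}$ are positive, too.

Let $P$ be the perfect closure of the normalization of $R'$. The element $\xi=x/M+m^{1/2}+m^{1/4}+\dots+m^{1/q}$ of $\Frac P$ satisfies $\xi^2+\xi=N^{-1}+m^{1/q}$. So $w=N^{1/2}\xi$ satisfies $w^2+N^{1/2}w=1+Nm^{1/q}$, and $\theta=w^2$ is a unit of $P$ with residue $1$. Such units form a uniquely divisible group. Choose $r,s\in\Q$ such that for $y'=y\theta^r$ and $z'=z\theta^s$ we have
\[
m(y',z')=m,\qquad N'\coloneqq N(y',z')=N/\theta=\xi^{-2}.
\]
Then $\theta^{-1}=N'(\xi^2+\xi+m^{1/q})=1+(N')^{1/2}+N'm^{1/q}$ lies in the perfect closure $P'$ of $k[[y',z']]$. Hence $y,z\in P'$. Moreover, $\xi$ and therefore $x$ lie in $\Frac P'$. Since $P'$ is normal, $P=P'$. Thus $R'$ has a finite purely inseparable extension which is a power series ring, and $R$ is tame. This proves Lemma \ref{lem:local}.\qed

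\section{Proof of Proposition \ref{prop:lift}: lifting to characteristic zero}\label{sec:lift}

\subsection{Fundamental groups}
We assume that $U$ is positive with respect to $H$. The use of the canonical connection below follows \cite{SB92}.

\begin{lemma}\label{lem:ample}
For sufficiently large and divisible $m$, a general $C\in|mH|$ is a smooth curve in $U$ on which $T_U$ is ample.
\end{lemma}
\begin{proof}
All line subbundles of $\Omega_U|_C$ have negative degree. If $\Omega_S$ is $\pi^*H$-stable, this follows from the restriction theorem \cite[Theorem 5.2]{Lan04}. Otherwise $\Omega_S$ is an extension of two rank one sheaves of negative degree, and the assertion is clear. We may assume $-K_X\cdot C\geq3$.

Ampleness is an open condition, so let $C$ be the generic fiber of the incidence variety $I\subseteq U\times|mH|$ over $|mH|$. Suppose that $T_U|_C$ is not ample. Since it has rank two and positive degree, some pullback $F^{e*}\Omega_U|_C$ by absolute Frobenius has a line subbundle $\cM$ of nonnegative degree. It is maximal destabilizing, hence defined over the field of definition of $C$. Take $e$ minimal, so $e\geq1$. By Cartier descent on $I$, the canonical connection does not preserve $\cM$. Its second fundamental form is a nonzero map $G\to\Omega_I|_C$, where $G$ is a line bundle of degree $2\deg\cM-p^eK_X\cdot C\geq2$.

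There is no nonzero map $G\to\Omega_U|_C$, so we get one to $\Omega_{I/U}|_C$. Let $N$ be the normal bundle of $C$. As $H^1(X,\cO_X)=0$, the dual of $\Omega_{I/U}|_C$ is the kernel of $H^0(N)\otimes\cO_C\to N$. By Serre duality it follows that
\[
H^0(N)\otimes H^0(G\otimes\omega_C)\to H^0(N\otimes G\otimes\omega_C)
\]
is not surjective. But $\deg N\geq2g(C)+1$ and $\deg(G\otimes\omega_C)\geq2g(C)$, so it is surjective by \cite[Theorem 6]{Mum70}, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:lift}\ref{item:finite},\ref{item:lifts}]
\ref{item:finite} Composing $C\hookrightarrow U$ with Frobenius we get a map $g\colon C'\to U$ with $H^1(g^*T_U(-c-c'))=0$ for two distinct points $c,c'$. Let $M$ be a smooth connected neighborhood of $g$ in the scheme of maps sending $c$ to $g(c)$, on which the evaluation at $c'$ is smooth. Since $C'$ is proper, $\pi_1(C'\times M)=\pi_1(C')\times\pi_1(M)$ \cite[X.1.7]{SGA1}. The pullback of a finite \'etale cover of $U$ is trivial on $\{c\}\times M$, hence on $\{c'\}\times M$. So every connected cover has degree at most that of the algebraic closure of $k(U)$ in $k(M)$.

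\ref{item:lifts} The obstructions lie in $H^2(S,T_S(-\log E))$, which is dual to $H^0(S,\Omega_S(\log E)\otimes\omega_S)$. A nonzero element of the latter embeds $\omega_U^{-1}$ into $\Omega_U$, contrary to positivity. So $(S,E)$ lifts formally. The ample divisor \eqref{eq:ample} is a combination of $K_S$ and components of $E$, so it lifts, too, and the lifting is projective.
\end{proof}

\begin{lemma}\label{lem:generic}
Put $\bU=\bS\setminus\bE$. Then $\bU_{\bar K}$ is the smooth locus of a klt del Pezzo surface. If $U$ is simply connected, so is $\bU_{\bar K}$.
\end{lemma}
\begin{proof}
The divisor $\bE_{\bar K}$ has the same weighted graph as $E$, so it contracts to klt singularities. The resulting surface is del Pezzo by Nakai's criterion, because \eqref{eq:ample} remains ample.

Let $V\to\bU_{\bar K}$ be a connected finite Galois \'etale cover. Lift $(C',c,c')$ and $g(c)$ to $W(k)$. Then $M$ lifts to a scheme of maps $\mathbf M$, smooth over $\bU$ by evaluation at $c'$. As above, $V$ splits over $\mathbf M_{\bar K}$. Replace $W(k)$ by a finite extension over which $V$ and this splitting are defined, and let $\mathbf V$ be the normalization of $\bU$ in $V$. Normalization commutes with smooth base change, so $\mathbf V\to\bU$ is \'etale over the generic point of $U$. By purity it is \'etale everywhere.

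The cover is trivial over $U$, hence over $C$. The curve $C$ lifts to $\mathbf C\subseteq\bU$, since $H^1(N)=0$. As $\mathbf C$ is proper, the cover is trivial over $\mathbf C$. So the preimage of $\mathbf C_{\bar K}$ consists of $\deg(V/\bU_{\bar K})$ disjoint complete curves of positive self-intersection. By the Hodge index theorem on a completion of $V$, this degree is one.
\end{proof}

\subsection{Rational curves with one prescribed puncture}
The next lemma is a variant, for an open target, of Runge theorems obtained by grafting rational curves, see \cite{Gou12,AF23,DGX26}. We give a direct proof.

\begin{lemma}\label{lem:Runge}
Let $Y$ be a smooth complex projective surface and let $D\subseteq Y$ be a reduced divisor. Assume that $V=Y\setminus D$ is topologically simply connected, and that each point of $V$ lies on a very free rational curve in $V$. Let $\gamma\colon(\C,0)\to Y$ be a holomorphic germ with $\gamma^*D=a\cdot[0]$. Then there is a morphism $f\colon\P^1\to Y$ with $f(0)=\gamma(0)$ and $f^*D=a\cdot[0]$.
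\end{lemma}
\begin{proof}
\emph{Step 1: charts.} Through each $x\in V$ pass two very free curves, immersed at $x$ and with distinct tangent directions. Deform the first along the second, and the second along a transversal arc. For a small disc $\D$ around $0$ we get holomorphic maps $\Psi_1,\Psi_2\colon\D\times\P^1\to V$ which restrict to charts $\D\times\D\hookrightarrow V$ centered at $x$ and satisfy
\begin{equation}\label{eq:charts}
\Psi_1(y,0)=\Psi_2(0,y).
\end{equation}

\emph{Step 2: a holomorphic map with small holes.} Since $V$ is simply connected, there is a continuous map $g\colon\P^1\to Y$ which equals $\gamma$ near a closed disc $D_0$ around $0$ and sends $\P^1\setminus\{0\}$ into $V$. Triangulate the complement of the interior of $D_0$ so finely that each triangle is mapped into a chart $\Psi_1(\D\times\D)$. Let $K_1$ be the union of $D_0$ and the $1$-skeleton. We can approximate $g|_{K_1}$ uniformly by a map $h$, holomorphic near $K_1$, with the same $a$-jet at $0$. Indeed, lift $g$ to an affine bundle over $Y$ with affine total space, apply Mergelyan's theorem in an ambient $\C^N$, correct the jet, and use a holomorphic tubular retraction. By Hurwitz's theorem $h^*D=a\cdot[0]$.

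In the $j$-th triangle choose a closed disc with analytic boundary, written as the union of an annulus $A_j$ and an inner disc $B_j$ meeting along an analytic circle. We choose them so that $h$ is holomorphic near $A_j$ and near the complement $K_0$ of the interiors of all these closed discs, and so that $h=\Psi_1(y_j,w_j)$ near $A_j$, for holomorphic $y_j,w_j$ with values in $\D$.

\emph{Step 3: filling the holes.} Fix interior points $\alpha_j\in A_j$, $\beta_j\in B_j$ and an integer $\ell$. We look for $f$ equal on $K_0$ to a small perturbation of $h$ with the same $a$-jet at $0$, and equal to
\[
\Psi_1(y_j+\sigma_j,\ \tilde w_j+\sigma_j')\ \text{ on }A_j,\qquad\Psi_2(\tau_j,\ \tilde y_j+\tau_j')\ \text{ on }B_j.
\]
The perturbation on $K_0$ is parametrized by a section of $h^*T_Y$, using a tubular neighborhood of the Stein graph of $h$. The unknowns $\sigma_j,\tau_j$ are holomorphic, and $\sigma_j',\tau_j'$ may have a pole of order at most $\ell$ at $\alpha_j,\beta_j$, respectively. The parameters $\tilde w_j,\tilde y_j$ are meromorphic functions on $A_j,B_j$.

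The matching conditions along the circles involve only the boundary values of the parameters. By \eqref{eq:charts} they hold, with all unknowns zero, for the following boundary values: $\tilde w_j=w_j$ on the outer circle of $A_j$, and $\tilde w_j=0$, $\tilde y_j=y_j$ on the inner one. By Runge's theorem these are limits of boundary values of meromorphic functions. By the implicit function theorem in H\"older spaces, it therefore suffices to show that the linearized matching map is surjective.

This linearization is the additive jump problem for a holomorphic vector bundle $\mathcal V_\ell$ on $\P^1$, glued from $h^*T_Y(-(a+1)[0])$, $\cO\oplus\cO(\ell\alpha_j)$ and $\cO\oplus\cO(\ell\beta_j)$ by the differentials of the charts. Its kernel and cokernel are $H^0(\mathcal V_\ell)$ and $H^1(\mathcal V_\ell)$. The duals $H^0(\mathcal V_\ell^\vee\otimes\omega_{\P^1})$ of the cokernels form a decreasing chain of finite-dimensional spaces. An element of their intersection annihilates the second coordinate direction of $\Psi_1$ on $A_j$ and that of $\Psi_2$ on $B_j$. By \eqref{eq:charts} these two directions span the bundle along the inner circle, so the element is zero. Hence $H^1(\mathcal V_\ell)=0$ for large $\ell$.

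The resulting map $f$ is continuous, and holomorphic off the circles. So it is holomorphic, hence algebraic. It maps $A_j\cup B_j$ into $V$, and $f^*D=a\cdot[0]$ on $K_0$ by Hurwitz's theorem.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:lift}\ref{item:one}]
The triple $(\bS,\bE,y)_{\bar K}$ is defined over a countable algebraically closed field, which we embed into $\C$. By Lemma \ref{lem:generic}, $\bU_\C$ is the smooth locus of a klt del Pezzo surface and has no nontrivial connected finite \'etale cover. Its topological fundamental group is finite \cite[Corollary 1.6]{KM99}, hence trivial. By \cite{Xu12} each of its points lies on a very free rational curve in $\bU_\C$. Lemma \ref{lem:Runge} gives the required curve over $\C$. The conditions on it are of finite type, so it exists over $\bar K$.
\end{proof}

\end{document}
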